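\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{KPP fronts in domains without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the KPP equation in a large class of
unbounded Dirichlet domains. Let $G$ be the Green function of $1-\Delta$. The
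front issuing from localized data passes an interior point $x$ at time
$\frac12\log\frac1{G(x)}+\frac34\log\log\frac1{G(x)}+O(1)$. Near the front, the
solution converges to an entire solution determined by the Martin kernel.

Our one large-scale hypothesis is that $\log G$ is $1$-Lipschitz up to an error
of order $(\text{distance})^\gamma$ with $\gamma<1/2$. The threshold $1/2$ is
sharp. The hypothesis holds in every smooth Lipschitz epigraph, where diffraction
can cause polynomial delays. The proof rests on an entropy argument: along
Brownian motion conditioned by $G$, the function $\log G$ is close to a
one-dimensional Brownian motion with drift.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the KPP equation in an unbounded domain with an absorbing
boundary:
\begin{equation}\label{eq:KPP}
\begin{cases}
\partial_tu=\Delta u+f(u)&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
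\end{cases}
\end{equation}
The domain $\Omega\subset\R^d$ is connected and \emph{uniformly smooth}: in each
ball of some fixed radius centered on $\partial\Omega$, it is a rotated epigraph
of a function whose $C^{2,1}$ norm is bounded by a fixed constant. The reaction
$f\in C^2([0,1])$ satisfies $f(0)=f(1)=0$, $f'(0)=1$, and $0<f(s)\le s$ on
$(0,1)$. The initial datum $u_0$ is nontrivial, takes values in $[0,1]$, and has
bounded support. We locate the resulting front and identify its limiting shape.

\subsection*{Motivation}

On the line, the front sits at $2t-\frac32\log t+O(1)$ and converges to the
minimal-speed traveling wave. This is Bramson's theorem \cite{Br}; see
\cite{HNRR,NRR} for analytic proofs. In $\R^d$ the coefficient $\frac32$ becomes
$\frac{d+2}2$, and the limiting shift depends on the direction \cite{Ga,Du,RRR}.
Logarithmic corrections have since been found in periodic media \cite{Sh}, on
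lattices \cite{Hu}, and in hyperbolic space \cite{GGQ}. In each of these settings,
symmetry supplies a coordinate in which the problem is nearly one-dimensional.

Much less is known in the presence of an unbounded boundary. Spreading
\emph{speeds} have been studied in general Neumann domains \cite{BHN}, in
Dirichlet cones \cite{LL}, and in the half-space \cite{BG}. The work closest to
ours is that of Berestycki, Graham, Kim, and Mallein \cite{BGKM}. For
$f(u)=u-u^2$, they prove that the Dirichlet half-space has a unique minimal-speed
wave, and they discover that its level sets bend logarithmically away from the
boundary. They ask whether solutions of the Cauchy problem converge to such waves,
and announce further work on the half-space.

We take up this question without assuming any symmetry. The front may then turn
corners, creep along curved walls, and collide with itself. There is no moving
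frame in which to work, and in general there is no traveling wave. We show that a
single linear object accounts for all of these effects. To our knowledge, the
published literature contains no bounded-error location of KPP fronts in such a
class of domains.

\subsection*{Results}

Let $\rho$ be the geodesic distance in $\Omega$, fix $o\in\Omega$, and set
$\delta(x):=\min\{1,\dist(x,\partial\Omega)\}$. Let $\Gamma(x,y)$ be the Dirichlet
Green function of $1-\Delta$ and write $G_\phi:=\int\Gamma(\cdot,y)\phi(y)\,dy$. We
fix a nonzero $0\le\phi_0\in C_c^\infty(\Omega)$ and define
\[
G:=G_{\phi_0},\qquad D:=-\log(G/\delta),\qquad
\xi(t,x):=D(x)-2t+\tfrac32\log t.
\]
Away from $o$, the function $G$ is comparable to $\Gamma(\cdot,o)$, and a different
$\phi_0$ changes $D$ by a bounded amount. Our hypothesis is that $D$ is almost
$1$-Lipschitz: for some $\Lambda<\infty$,
\begin{equation}\label{eq:H}\tag{H$_\gamma$}
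|D(x)-D(y)|\le\rho(x,y)+\Lambda\big(1+\rho(x,y)^\gamma\big)
\qquad\text{for all }x,y\in\Omega.
\end{equation}

\begin{theorem}\label{thm:location}
Assume \eqref{eq:H} for some $\gamma\in(0,\frac12)$. There are $c,C>0$ such that
for all $t\ge1$ and $x\in\Omega$,
\[
c\,\delta(x)(1+\xi_+)e^{-\xi_+}\one_{\{\xi\le\sqrt t\}}
\;\le\;u(t,x)\;\le\;C\,\delta(x)(1+\xi_+)e^{-\xi_+}.
\]
\end{theorem}

Thus the front passes $x$ at time $\frac12D(x)+\frac34\log D(x)+O(1)$, uniformly up
to the boundary. The geometry enters only through $D$, and Bramson's coefficient
$\frac32$ is universal. In $\R^d$ we have $D=|x|+\frac{d-1}2\log|x|+O(1)$, which
gives the coefficient $\frac{d+2}2$. When $f(u)=u-u^2$ and $u_0$ is the indicator
of a ball, $u(t,x)$ is the probability that branching Brownian motion started at
$x$ and killed on $\partial\Omega$ occupies that ball at time $t$.

We next describe the shape of the front. Call $(t_n,x_n)$ a \emph{front sequence}
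if $t_n\to\infty$, $\xi(t_n,x_n)$ is bounded, $\inf_n\delta(x_n)>0$, the domains
$\Omega-x_n$ converge locally in $C^2$, and the limit
\[
K(x,y):=\lim_{n\to\infty}t_n^{-3/2}e^{2t_n}\,\Gamma(x_n+x,y)
\]
exists for all $x\in\Omega_\infty$ and $y\in\Omega$. Here $\Omega_\infty$ is the
component of the limiting domain that contains $0$. The function $K$ is a multiple
of a Martin kernel. By Harnack's inequality, any sequence with the first three
properties has a front subsequence. The initial datum enters the limit through
\begin{equation}\label{eq:phiT}
\phi_T(y):=\pi^{-1/2}e^{-2T}\big(D(y)-2T\big)_+\,u(T,y),
\end{equation}
an analytic counterpart of the derivative martingale of \cite{LS,BGKM}.

\begin{theorem}\label{thm:convergence}
Assume \eqref{eq:H} for some $\gamma\in(0,\frac12)$, and assume $f'\le1$. For every
front sequence, the limit
\[
h(x):=\lim_{T\to\infty}\int_\Omega K(x,y)\phi_T(y)\,dy
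\]
exists and is a positive Dirichlet solution of $\Delta h=h$ in $\Omega_\infty$.
There is exactly one solution $0\le U_h\le1$ of \eqref{eq:KPP} on
$\R\times\Omega_\infty$ such that
\begin{equation}\label{eq:tail}
U_h=(1+o(1))\,\xi_h\,e^{2t}h\qquad\text{uniformly as }\;
\xi_h:=-\log(h/\delta)-2t\to+\infty.
\end{equation}
Moreover, $u(t_n+t,x_n+x)\to U_h(t,x)$ locally uniformly in
$\R\times\Omega_\infty$.
\end{theorem}

If $\Omega_\infty=\R^d$ and $h$ is an exponential, then $U_h$ is the planar wave. A
mixture of exponentials describes colliding fronts; entire solutions in $\R^d$ have
recently been classified in \cite{GWZ}. The next result shows that \eqref{eq:H}
holds widely and that our range of $\gamma$ is sharp.

\begin{theorem}\label{thm:geometry}
\leavevmode
\begin{enumerate}
\item[(i)] Every uniformly smooth epigraph of a globally Lipschitz function
satisfies \eqref{eq:H} with $\gamma=\frac13$. There,
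$-C\le D(x)-\rho(x,o)\le C(1+\rho(x,o)^{1/3})$.
\item[(ii)] For every $\nu\in(0,\frac13)$, there is such an epigraph in $\R^2$ in
which $D(x)-\rho(x,o)\ge c\rho(x,o)^\nu$ along a curve going to infinity.
\item[(iii)] Let $\gamma\in[\frac13,1)$ and $\alpha=\frac{1-\gamma}2$. Let $\Omega$
be a smooth convex domain of revolution that agrees with $\{|x'|<x_1^\alpha\}$
where $x_1\ge1$. Then \eqref{eq:H} holds. If $\gamma>\frac12$, the conclusion of
Theorem~\ref{thm:location} fails: $u(t,x)\le C\exp(-ct^{2\gamma-1})$ at the point
of the axis where $\xi(t,x)=0$.
\end{enumerate}
\end{theorem}

By (ii), a gently curved wall can delay the front by a power of $t$, and
Theorem~\ref{thm:location} still locates it up to a constant. The exponent
$\frac13$ is that of creeping rays in optics \cite{Ke} and of Brownian motion
avoiding a disk \cite{FS,VSN}.

Finally, when the domain does have a translation symmetry, the limit is a wave.

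\begin{corollary}\label{cor:cylinder}
Assume $f'\le1$, and let $\Omega=\R\times\omega$, where $\omega\subset\R^{d-1}$ is
a half-line or a uniformly smooth Lipschitz epigraph. Let $p^\omega$ be the
Dirichlet heat kernel of $\omega$, fix $y_0\in\omega$, and set
\[
m(t):=2t-\tfrac32\log t+\log p_t^\omega(y_0,y_0).
\]
There is a traveling wave $\Psi$ of speed $2$, independent of $u_0$, and a shift
$x_\infty(u_0)$ such that $u(t,m(t)+x_1,y)\to\Psi(x_1-x_\infty,y)$ locally
uniformly as $t\to\infty$.
\end{corollary}

For example, if $\omega$ is a smoothed planar sector of angle $\Theta$, then
$m(t)=2t-(\frac52+\frac\pi\Theta)\log t+O(1)$. In the setting of \cite{BGKM},
their uniqueness theorem identifies $\Psi$ with their wave after a rescaling of
space. Their logarithmic shift is the term $-\log y$ in $\xi_h$ for $h=ye^{-x_1}$.

\begin{remark}
We do not decide the borderline case $\gamma=\frac12$. Our method also relies on the
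KPP inequality $f(s)\le s$, and does not treat pushed or bistable fronts.
\end{remark}

\subsection*{Organization}

Section~\ref{sec:diffusion} proves a strong invariance principle for Brownian
motion conditioned by $G$. This is the main new ingredient. We use it to prove
Theorem~\ref{thm:location} in Section~\ref{sec:location} and
Theorem~\ref{thm:convergence} in Section~\ref{sec:convergence}.
Section~\ref{sec:geometry} proves Theorem~\ref{thm:geometry} and
Corollary~\ref{cor:cylinder}. In Sections~\ref{sec:diffusion}--\ref{sec:convergence}
we fix $\gamma\in(0,\frac12)$ and assume \eqref{eq:H}.

\section{Brownian motion conditioned by the Green function}\label{sec:diffusion}

We will need to perturb $G$ and to pass to limits, so we work with a class of
functions that contains it.

\begin{definition}
A \emph{gauge} is a function $h\in C^2(\overline\Omega)$, positive in $\Omega$ and
zero on $\partial\Omega$, with two properties. First, $\Delta h=(1-\kappa)h$, where
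$\kappa$ is locally H\"older in $\Omega$ and $0\le\kappa\le\Lambda$. Second,
$D_h:=-\log(h/\delta)$ satisfies \eqref{eq:H}.
\end{definition}

Fix a gauge and put $z:=-\log h$ and $b:=\nabla\log h$. Then
\begin{equation}\label{eq:z}
\Delta z=-\operatorname{div}b=|b|^2-1+\kappa.
\end{equation}
Under $\P_x$, let $X$ solve $dX=2b(X)\,ds+\sqrt2\,d\mathbf B$ with $X_0=x$. We kill
$X$ at rate $\kappa(X)$, call the killing time $\tau$, and set $X_s=X_\tau$ for
$s\ge\tau$. This is the Doob transform by $h$ of Brownian motion killed at rate $1$
and on $\partial\Omega$. Let $dW=-\frac b{|b|}(X)\cdot d\mathbf B$, using a fixed
unit vector when $b(X)=0$ or $s\ge\tau$. Then $W$ is a standard Brownian motion on
$\R$. Define the continuous process
\[
Y_s:=D_h(X_s)-D_h(x)+2(s\wedge\tau)-\sqrt2\,W_{s\wedge\tau}.
\]

\begin{proposition}\label{prop:coupling}
For all $x\in\Omega$, $r\ge1$, and $\lambda>0$,
\[
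\P_x\Big(\sup_{s\le r}|Y_s|>\lambda r^\gamma\Big)\le Ce^{-c\lambda}.
\]
\end{proposition}

In this section, constants depend only on $d,\gamma,\Lambda$, and the smoothness of
$\Omega$.

\subsection{Strategy}
By It\^o's formula and \eqref{eq:z}, before time $\tau$,
\begin{equation}\label{eq:Ito}
dz(X_s)=\sqrt2\,|b|\,dW-(2+\Delta z-2\kappa)\,ds.
\end{equation}
We must control the time integral of $\Delta z$. No useful pointwise bound is
available, since $\Delta z$ is of order $\delta^{-2}$ near the boundary and can be
of order $-1$ where geodesics meet. Instead, we compare two speeds. Let $I$ be the
Fisher information of the law of $X_s$. Up to small errors, $z(X_s)$ decreases on
average at rate $2+I/2$, whereas no $1$-Lipschitz function of $X_s$ can decrease
faster than $2+I/4$. Since $z$ is almost $1$-Lipschitz, $I$ must be small. The
underlying identities for the entropy and the current are familiar from the theory
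of Schr\"odinger bridges \cite{Le}.

\subsection{Preliminaries}
The interior and boundary Harnack inequalities and elliptic estimates give, without
using \eqref{eq:H},
\begin{equation}\label{eq:Harnack}
|D_h(x)-D_h(y)|\le C(1+\rho(x,y))\qquad\text{and}\qquad|b|\le C/\delta.
\end{equation}
Let $p_s$ be the Dirichlet heat kernel of $\Omega$, and write $\rho=\rho(x,y)$. On
any Riemannian manifold, an on-diagonal bound $Cs^{-d/2}$ implies a Gaussian bound
in the geodesic distance \cite[Theorem~1.1]{Gr}. Thus
$p_s(x,y)\le Cs^{-d/2}e^{-\rho^2/(5s)}$ for all $s>0$. Gradient estimates at the
boundary and the semigroup property then yield, for $s\le1$,
\begin{equation}\label{eq:heat}
p_s(x,y)\le\frac{C\delta(x)}{\delta(x)+\sqrt s}\,s^{-d/2}e^{-\rho^2/(Cs)},\qquad
p_1(x,y)\le C\delta(x)\delta(y)e^{-\rho^2/C}.
\end{equation}
On $\{s<\tau\}$, the position $X_s$ has density
$\mu_s(y):=e^{-s}p_s(x,y)h(y)/h(x)$, and $(\tau,X_\tau)$ has density
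$\kappa(y)\mu_s(y)$. Since $h$ vanishes on $\partial\Omega$ and grows at most
exponentially, Duhamel's formula shows that $\int\mu_s+\int_0^s\!\int\kappa\mu=1$.
Hence $X$ does not leave $\Omega$. From \eqref{eq:Harnack}, \eqref{eq:heat}, and
$\delta(y)\le\delta(x)+\rho$, we get
\begin{equation}\label{eq:mu}
\mu_s(y)\le Cs^{-d/2}e^{-\rho^2/(Cs)}\quad(s\le1),\qquad
\mu_1(y)\le C\delta(y)^2e^{-\rho^2/C}.
\end{equation}
By the Markov property, $\P_x(\delta(X_s)<\theta,\,\tau>s)\le C\theta^2$ for
$s\ge1$. Allowing for killing during $[1,s]$ gives
$\P_x(\delta(X_s)<\theta,\,\tau>1)\le Cs\theta^2$. Therefore
\begin{equation}\label{eq:moments}
\E_xe^{\rho(x,X_s)}\le e^{C(1+s)}\ \ (s\ge0),\qquad
\E_x\big[|\log\delta(X_s)|;\tau>1\big]\le C\log(1+s)\ \ (s\ge1).
\end{equation}

We also record Agmon's identity \cite{Ag}. If $\psi$ is bounded and Lipschitz and
$\chi=e^\psi G$, then testing the equation for $G$ against $e^{2\psi}G$ gives
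\begin{equation}\label{eq:Agmon}
\int_\Omega|\nabla\chi|^2+(1-|\nabla\psi|^2)\chi^2=\int_\Omega e^{2\psi}G\phi_0.
\end{equation}
The choice $\psi=\min\{\rho(\cdot,o),R\}$ yields
$\int_{\{\rho(\cdot,o)>R\}}G^2\le Ce^{-2R}$. By \eqref{eq:Harnack},
\begin{equation}\label{eq:Dlower}
D\ge\rho(\cdot,o)-C.
\end{equation}

\subsection{The entropy estimate}
Fix $x$ and $r\ge2$, and define
\[
\cA:=\int_1^r\Delta z(X_s)\one_{\{s<\tau\}}\,ds,\qquad
I(s):=\int_\Omega\frac{|\nabla\mu_s|^2}{\mu_s},\qquad\bar I:=\int_1^rI(s)\,ds.
\]

\begin{lemma}\label{lem:entropy}
Each of $\bar I$, $\E_x\cA$, and $\int_1^r\!\int(|b|-1)^2\mu$ is at most
$Cr^\gamma$.
\end{lemma}

\begin{proof}
Let $J:=2b\mu-\nabla\mu$, so that
$\partial_s\mu=-\operatorname{div}J-\kappa\mu$. For $s\in[1,r]$, Schauder estimates
show that $\mu/\delta^2$, $|\nabla\mu|/\delta$, $|J|/\delta$, and $\partial_s\mu$
are bounded and have Gaussian decay in $\rho(x,\cdot)$. Also
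$|b|^2+|\Delta z|\le C\delta^{-2}$. This justifies the integrations by parts below.
In particular,
\begin{equation}\label{eq:ibp}
\int b\cdot\nabla\mu=\int\mu\,\Delta z.
\end{equation}

\emph{Step 1: entropy.} Differentiate
$\int[(\mu+\theta)\log(\mu+\theta)-\theta\log\theta]$ in $s$, integrate over
$[1,r]$, and let $\theta\downarrow0$. By monotone and dominated convergence and
\eqref{eq:ibp},
\[
\bar I=2\E_x\cA+\int\mu_1\log\mu_1-\int\mu_r\log\mu_r
-\int_1^r\!\!\int\kappa\mu(1+\log\mu).
\]
The first entropy is at most $C$ by \eqref{eq:mu}. For the last two terms, we use
$-\mu\log\mu\le\lambda\mu+e^{-\lambda}$ with
$\lambda(y)=\rho(x,y)/r+(d+1)\log r$. We have $\int e^{-\lambda}\le C/r$, and
$\E_x\lambda(X_r)\le C\log r$ by \eqref{eq:moments}. Hence
\begin{equation}\label{eq:step1}
\bar I\le2\E_x\cA+C\log r.
\end{equation}

\emph{Step 2: the speed of a Lipschitz function.} By \eqref{eq:z} and
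\eqref{eq:ibp},
\[
\int\frac{|J|^2}\mu=4\int\mu|b|^2-4\int\mu\,\Delta z+I\le4\int\mu+I.
\]
Set $\bar m:=\int_1^r\!\int\mu\le r$ and $Q:=\int_1^r\!\int(|J|-2\mu)^2/\mu$. Since
$|J|=\mu+\frac{|J|^2}{4\mu}-\frac{(|J|-2\mu)^2}{4\mu}$, we find
\[
\int_1^r\!\!\int|J|\le2\bar m+\tfrac14\bar I-\tfrac14Q.
\]
Let $\theta:=\frac12r^{\gamma-1}$ and
$\zeta(y):=\inf_{y'}\{D_h(y')+(1+\theta)\rho(y,y')\}$. Then
$|\nabla\zeta|\le1+\theta\le\frac32$, and \eqref{eq:H} gives
$D_h-Cr^\gamma\le\zeta\le D_h$. Write $[F]:=\E_x[F(X_r)-F(X_1);\tau>1]$. Because
$X$ is frozen when it is killed,
\[
[\zeta]=\int_1^r\!\!\int J\cdot\nabla\zeta
\ge-2\bar m-r^\gamma-\tfrac38\bar I+\tfrac14Q.
\]

\emph{Step 3: comparison.} By \eqref{eq:Ito} and $\iint\kappa\mu\le1$, we have
$[z]\le-2\bar m-\E_x\cA+2$. On the other hand, $D_h=z+\log\delta$, so
\eqref{eq:moments} gives $[\zeta]-[z]\le Cr^\gamma$. Therefore
\[
\E_x\cA-\tfrac38\bar I+\tfrac14Q\le Cr^\gamma.
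\]
With \eqref{eq:step1}, this yields $\frac18\bar I+\frac14Q\le Cr^\gamma$, and then
$\E_x\cA\le Cr^\gamma$. Finally, $2b\mu=J+\nabla\mu$ implies
$4\int_1^r\!\int(|b|-1)^2\mu\le2Q+2\bar I$.
\end{proof}

The lemma bounds only the mean of $\cA$. To rule out cancellation, we observe that
$e^{-2\cA}$ is the Jacobian of the stochastic flow, which cannot expand volume very
much.

\begin{lemma}\label{lem:Jacobian}
We have $\E_x\cA_-\le C\log r$.
\end{lemma}

\begin{proof}
For $s\ge1$, let $\tilde\mu_s$ be the density of $X_s$ on $\{s<\tau\}$ weighted by
$\exp(-2\int_1^s\Delta z(X))$. By \eqref{eq:z}, its forward equation is
\[
\partial_s\tilde\mu
=\Delta\tilde\mu-2\operatorname{div}(b\tilde\mu)-(\kappa+2\Delta z)\tilde\mu
=\Delta\tilde\mu-2b\cdot\nabla\tilde\mu-\kappa\tilde\mu.
\]
Kill the process outside a smooth relatively compact subdomain, apply the maximum
principle, and exhaust $\Omega$. This gives $\tilde\mu_s\le\sup\mu_1\le C$. By
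\eqref{eq:moments}, the event $E=\{|X_r-x|\le Mr\}$ has probability at least
$1-e^{-r}$ for a large constant $M$. Summing over survival and killing,
\[
\E_x\big[e^{-2\cA};E,\tau>1\big]\le C(1+\Lambda r)(Mr)^d.
\]
Jensen's inequality gives $\E_x[\cA_-;E]\le C\log r$. Off $E$ we use $\cA\ge-r$,
which follows from \eqref{eq:z}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
We claim that $\E_x|Y_s|\le C_1r^\gamma$ for all $x$ and $s\le r$. For $s\le2$ this
follows from \eqref{eq:Harnack} and \eqref{eq:moments}. For $s\ge2$, define $\cA$
with $s$ in place of $r$. On $\{\tau>1\}$, \eqref{eq:Ito} gives
\[
Y_s-Y_1=\sqrt2\int_1^{s\wedge\tau}(|b|-1)\,dW-\cA+2\int_1^{s\wedge\tau}\kappa
+\log\frac{\delta(X_s)}{\delta(X_1)}.
\]
The claim follows from Lemmas~\ref{lem:entropy} and \ref{lem:Jacobian} and
\eqref{eq:moments}.

We conclude as in the John--Nirenberg inequality. Let $\sigma$ be the first time at
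which $|Y|=8C_1r^\gamma$. On $\{\sigma\le r\}$, the strong Markov property shows
that $|Y_r-Y_\sigma|\le4C_1r^\gamma$ with conditional probability at least
$\frac34$. Thus
$\frac34\P_x(\sigma\le r)\le\P_x(|Y_r|\ge4C_1r^\gamma)\le\frac14$ for every $x$.
Since $Y$ is continuous, iteration gives
$\P_x(\sup_{s\le r}|Y_s|\ge8jC_1r^\gamma)\le3^{-j}$ for $j\in\mathbb N$.
\end{proof}

\section{Location of the front}\label{sec:location}

We now prove Theorem~\ref{thm:location}. As in \cite{Br,HNRR}, the nonlinearity
acts like an absorbing barrier. The error in Proposition~\ref{prop:coupling} is
unbounded, so we cannot use one coupling over the whole time interval. We instead
renew the coupling on each scale, in the spirit of \cite{DW}: first through dyadic
times, and then from the diffusive scale down to the front.

\subsection{Barriers}
Fix $a\in(\max\{\gamma,\frac14\},\frac12)$ and $\eps:=\frac12-a<\frac14$. Given a
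gauge $h$, a duration $r\ge1$, and $\eta_0\in\R$, define
\[
\eta_s:=\eta_0+D_h(X_s)-D_h(x)+2s\quad(s<\tau),\qquad
\beta_s:=\eta_0+\sqrt2\,W_s,
\]
and the events
\[
\cS^\pm:=\Big\{\tau>r,\ \min_{s\le r}\eta_s>\pm r^a\Big\},\qquad
\cR:=\Big\{\sup_{s\le r}|Y_s|\le r^a\Big\}.
\]
By Proposition~\ref{prop:coupling}, $\P_x(\cR^c)$ decays faster than any power of
$r$, and $\sup_{s<r\wedge\tau}|\eta_s-\eta_0|/\sqrt r$ has uniformly exponential
tails. We always arrange that
\begin{equation}\label{eq:far}
\eta_0+D_h(y)-D_h(x)+2r<-3r^a\qquad\text{for all }y\in\supp\kappa.
\end{equation}
Then $\beta_\tau<0$ on $\cR\cap\{\tau\le r\}$. Hence on $\cR$, with minima over
$[0,r]$,
\begin{equation}\label{eq:sandwich}
\{\min\beta>2r^a\}\subset\cS^+\subset\cS^-\subset\{\min\beta>-2r^a\}.
\end{equation}

Now suppose that $\Lambda^{-1}G\le h\le\Lambda G$ and that $\kappa$ has bounded
support. Constants may depend on $f$ and $u_0$ as well. Set
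\[
\eta(t,x):=D_h(x)-2t,\qquad w:=e^{-2t}u/h,\qquad\text{so that }u=\delta e^{-\eta}w.
\]
For $t\ge1$ we have $u\le C\delta$ by \eqref{eq:heat}. We also have
$u\le Ce^{2t}G$, because the right side is a supersolution. Thus
\begin{equation}\label{eq:crude}
w\le C\qquad\text{and}\qquad w\le Ce^\eta\qquad\text{for }t\ge1.
\end{equation}
Moreover, $\partial_tw=\Delta w+2b\cdot\nabla w-\kappa w-gw$, where
$g:=1-f(u)/u\in[0,Cu]$. Consequently,
\begin{equation}\label{eq:FK}
\exp\Big(-\int_0^sg(t+r-s',X_{s'})\,ds'\Big)\,w(t+r-s,X_s)\one_{\{s<\tau\}}
\end{equation}
is a bounded martingale on $[0,r]$. Take $\eta_0=\eta(t+r,x)$, so that
$\eta_s=\eta(t+r-s,X_s)$. On $\cS^+$, \eqref{eq:crude} gives $g\le Ce^{-r^a}$ along
the path. Hence
\begin{equation}\label{eq:steplow}
w(t+r,x)\ge(1-Cre^{-r^a})\,\E_x[w(t,X_r);\cS^+].
\end{equation}
Stopping \eqref{eq:FK} when $\eta_s\le-r^a$, we likewise obtain
\begin{equation}\label{eq:stepup}
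w(t+r,x)\le\E_x[w(t,X_r);\cS^-]
+Ce^{\min\{\eta_0,-r^a\}}\,\P_x\Big(\inf_{s<r\wedge\tau}\eta_s\le-r^a\Big).
\end{equation}

\subsection{The diffusive scale}
We compare $w$ with the functions
\[
\Phi_0(t,\eta):=t^{-3/2}\eta_+e^{-\eta^2/(4t)}\qquad\text{and}\qquad
\Phi_1(t,\eta):=t^{-1}(1+\eta^2/t)^{-2},
\]
evaluated at $\eta=\eta(t,x)$.

\begin{lemma}\label{lem:outer}
There is $C_0$, depending only on $a$, with the following property. Let
$B\in(0,1]$ and $T\ge T_0(B,\Lambda)$, and suppose $D_h\le T$ on $\supp\kappa$.
\begin{enumerate}
\item[(i)] If $A\ge1$ and $w\le A(\Phi_0+B\Phi_1)$ at time $T$, then for $t\ge2T$,
\[
w\le A\big[(1+C_0B)\Phi_0+2B(T/t)^\eps\Phi_1\big].
\]
\item[(ii)] If $A>0$ and $w\ge A(\Phi_0-B\Phi_1)$ at time $T$, then for $t\ge2T$,
\[
w\ge A\big[(1-C_0B)\Phi_0-2B(T/t)^\eps\Phi_1\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_r$ be the Dirichlet heat semigroup on the half-line, with $S_rF=0$ on
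$(-\infty,0]$. Take $t\ge T$, $r\in[t,3t]$, and $\eta_0=\eta(t+r,x)$. Then
\eqref{eq:far} holds. We claim that for $\Phi\in\{\Phi_0,\Phi_1\}$,
\begin{equation}\label{eq:onestep}
\big|\E_x[\Phi(t,\eta_r);\cS^\pm]-S_r\Phi(t,\cdot)(\eta_0)\big|
\le Ct^{-\eps}\Phi_1(t,\eta_0).
\end{equation}
Indeed, $S_r\Phi(t,\cdot)(\eta_0)=\E[\Phi(t,\beta_r);\min\beta>0]$, and
\[
\Phi+\sqrt t\,|\partial_\eta\Phi|\le C\Phi_1,\qquad
\Phi_1(t,\eta')\le C\Phi_1(t,\eta)\big(1+|\eta'-\eta|/\sqrt t\big)^4.
\]
By these bounds and Cauchy--Schwarz, the event $\cR^c$ contributes an admissible
error. On $\cR$, replacing $\eta_r$ by $\beta_r$ costs at most
$Ct^{a-1/2}\Phi_1(t,\eta_0)$. By \eqref{eq:sandwich}, the events $\cS^\pm$ and
$\{\min\beta>0\}$ differ on $\cR$ only if $|\min\beta|\le2r^a$. This has probability
at most $Ct^{-\eps}e^{-c\eta_0^2/t}$, and $\Phi\le C/t$. This proves
\eqref{eq:onestep}. The last term of \eqref{eq:stepup} is also at most
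$Ct^{-\eps}\Phi_1(t,\eta_0)$, by the exponential tails of $\eta_s-\eta_0$.

Next, $S_r\Phi_0(t,\cdot)=\Phi_0(t+r,\cdot)$, and there is an absolute constant
$C_1$ such that
\[
S_r\Phi_1(t,\cdot)\le\tfrac34\Phi_1(t+r,\cdot)+C_1\Phi_0(t+r,\cdot).
\]
To see this, scale to $t=1$. As $\eta\to\infty$, the ratio of $S_r\Phi_1(1,\cdot)$
to $\Phi_1(1+r,\cdot)$ tends to $1/(1+r)\le\frac12$. On bounded intervals,
$S_r\Phi_1\le C\eta_+$.

Suppose that $w\le A(A_j\Phi_0+B_j\Phi_1)$ at time $2^jT$. By \eqref{eq:stepup} and
the above, the same bound holds on $[2^{j+1}T,2^{j+2}T]$ with
\[
A_{j+1}=A_j+C_1B_j,\qquad
B_{j+1}=\tfrac34B_j+C(2^jT)^{-\eps}(|A_j|+B_j+1).
\]
Start from $A_0=1$ and $B_0=B$, and let $C_0:=C_1/(1-2^{-\eps})$. Since
$2^{-\eps}>\frac34$, induction shows that $B_j\le2^{-\eps j}B$ and
$|A_j-1|\le C_0B$ when $T$ is large. This proves (i). For (ii), we apply
\eqref{eq:steplow} to the bound $w\ge A(A_j\Phi_0-B_j\Phi_1)$. This gives the same
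recursion with $A_{j+1}=A_j-C_1B_j$. As \eqref{eq:steplow} has no additive error,
$A$ may be arbitrarily small.
\end{proof}

\subsection{From the diffusive scale to the front}
Lemma~\ref{lem:outer} places the barrier with a precision of order $t^a$. The next
lemma improves a precision $L$ to $L^{1-\eps}$.

\begin{lemma}\label{lem:shrink}
Let $h$ be any gauge. Let $L$ be large, $r:=L^{2+2\eps}$, and $L':=L^{1-\eps}$.
Under \eqref{eq:far},
\begin{align}
\E_x[(\eta_r)_++L;\cS^-]&\le(1+CL^{-\eps})(\eta_0)_++L'/2,\label{eq:shrinkup}\\
\E_x[\eta_r-L;\cS^+]&\ge(1-CL^{-\eps})\eta_0-L'/2
\qquad\text{if }\eta_0\ge0.\label{eq:shrinklow}
\end{align}
\end{lemma}

\begin{proof}
For $\theta\in\R$, we have $\E[\beta_r-\theta;\min\beta>\theta]=(\eta_0-\theta)_+$
and $\P(\min\beta>\theta)\le(\eta_0-\theta)_+/\sqrt r$. Use these with
$\theta=\pm2r^a$ and \eqref{eq:sandwich}. The event $\cR^c$ contributes at most
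$C((\eta_0)_++1)/r$. It remains to note that $L/\sqrt r=L^{-\eps}$ and
$r^a=L^{1-\eps-2\eps^2}=o(L')$.
\end{proof}

We will use the following consequence twice. Let $\xi=D_h-2t+\mathrm{const}$ and
$0\le V\le Ce^\xi$, and suppose that $V(t+r-s,X_s)\one_{\{s<\tau\}}$ is a
submartingale. Take $\eta_0=\xi(t+r,x)$ and stop when $\eta_s\le-r^a$. Since
$r^a\ge\sqrt L$, \eqref{eq:shrinkup} shows that for large $L$ and
$A\ge e^{-\sqrt L}$,
\begin{equation}\label{eq:improve}
V(t,\cdot)\le A(\xi_++L)\quad\Longrightarrow\quad
V(t+r,\cdot)\le A(1+CL^{-\eps})(\xi_++L').
\end{equation}

\begin{proposition}\label{prop:inner}
Suppose that $A^\pm>0$ and that, for large $t$,
\[
A^-\Phi_0-Ct^{-\eps}\Phi_1\le w\le A^+\Phi_0+Ct^{-\eps}\Phi_1.
\]
Put $\xi:=\eta+\frac32\log t$ and $V:=t^{3/2}w$, so that $u=\delta e^{-\xi}V$. There
are $C$ and $L_*$ such that for each $L\ge L_*$ and all large $t$,
\begin{align*}
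V&\le A^+(1+CL^{-\eps})(\xi_++L)&&\text{everywhere},\\
V&\ge A^-(1-CL^{-\eps})(\xi-L)&&\text{where }\xi\le t^{1/2-\eps/3}.
\end{align*}
\end{proposition}

\begin{proof}
Fix a large final time $t_*$. Within this proof we freeze the logarithm, setting
$\xi=\eta+\frac32\log t_*$ and $V=t_*^{3/2}w$. We still have $u=\delta e^{-\xi}V$ and
$V\le Ce^\xi$. Let $R:=t_*^{1/2-\eps/3}$ and
\[
L_0:=C_2t_*^a,\quad L_{k+1}:=L_k^{1-\eps},\quad r_k:=L_k^{2+2\eps},\quad
t_0:=t_*-t_*^{1-\eps},\quad t_{k+1}:=t_k+r_k.
\]
We stop at the first $k$ with $L_k\le L$. Since
$\sum r_k\le Cr_0=o(t_*^{1-\eps})$, all $t_k$ are less than $t_*$. Condition
\eqref{eq:far} holds at each step. We show by induction that on $[t_k,t_*]$,
\begin{equation}\label{eq:induction}
V\le A_k^+(\xi_++L_k)\ \text{ everywhere},\qquad
V\ge A_k^-(\xi-L_k)\ \text{ where }\xi\le R,
\end{equation}
with $A_0^\pm=A^\pm(1\pm Ct_*^{-\eps})$ and $A_{k+1}^\pm=A_k^\pm(1\pm CL_k^{-\eps})$.
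The sequence $L_k$ decreases at least geometrically, so the proposition will
follow.

For $k=0$, \eqref{eq:induction} follows from the hypothesis when $C_2$ is large,
because $\eta-\eta_+^3/(4t)\le t^{3/2}\Phi_0\le\eta_+$ and $R^3/t_*=t_*^a$. The
inductive step for the upper bound is \eqref{eq:improve}. This proves the upper
bound of the proposition, and so $g\le Cu\le Ce^{-\xi/2}$ for $\xi\ge0$ at large
times.

For the lower bound, let $r=r_k$ and $\eta_0=\xi(t+r,x)$ with
$t_k\le t\le t_*-r$. If $\eta_0\le L_{k+1}$, there is nothing to prove. If
$\sqrt r\le\eta_0\le R$, then $\eta_0-L_k\ge(1-L_k^{-\eps})\eta_0$, and we use
\eqref{eq:induction} at time $t+r$. In the remaining case, the exponential factor
in \eqref{eq:FK} is at least $1-Cre^{-r^a/2}\ge1-L_k^{-\eps}$ on $\cS^+$. Moreover,
$\E_x[\eta_r;\eta_r>R,\tau>r]\le1$, since $\sqrt r\le Rt_*^{-\eps/6}$. Hence
\[
V(t+r,x)\ge A_k^-(1-L_k^{-\eps})\big(\E_x[\eta_r-L_k;\cS^+]-1\big),
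\]
and \eqref{eq:shrinklow} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
Take $h=G$ and $B=\min\{1,\frac1{2C_0}\}$, and fix a large $T$. Since $u(T,\cdot)$
has Gaussian decay, the hypothesis of Lemma~\ref{lem:outer}(i) holds with a large
$A$. By \eqref{eq:Dlower}, the set where $\Phi_0>B\Phi_1$ at time $T$ is bounded,
and by Hopf's lemma $w(T,\cdot)$ is bounded below there. So the hypothesis of (ii)
holds with a small $A$. Thus for large $t$,
\begin{equation}\label{eq:outer}
c\Phi_0-Ct^{-\eps}\Phi_1\le w\le C\Phi_0+Ct^{-\eps}\Phi_1.
\end{equation}
Proposition~\ref{prop:inner} and $u\le C\delta$ give the upper bound of the
theorem. Proposition~\ref{prop:inner} and \eqref{eq:outer} give the lower bound for
$2L_*\le\xi\le\sqrt t$. Bounded times are covered by the Gaussian bound and Hopf's
lemma.

It remains to show that $u\ge c\delta$ where $\xi\le2L_*$. Let $\lambda_1$ be the
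bottom of the Dirichlet spectrum of $-\Delta$ in $\Omega$. If $r$ is large and
$D(x)\ge4r$, then $\P_x(\tau>r)\ge\frac12$ by Proposition~\ref{prop:coupling}. Since
$\sqrt{\mu_s}\in H_0^1(\Omega)$, Lemma~\ref{lem:entropy} gives
$2\lambda_1(r-1)\le\bar I\le Cr^\gamma$. Hence $\lambda_1=0$, and some smooth
relatively compact subdomain has principal eigenvalue less than $1$. A small
multiple of its eigenfunction is a stationary subsolution lying below
$u(1,\cdot)$. The solution $\underline u$ starting from it is nondecreasing in time,
and $u(t,\cdot)\ge\underline u(t-1,\cdot)$.

Let $t$ be large and $\xi(t,x)\le2L_*$. If $D(x)$ is large, there is a large
$t'\le t-1$ at which $\xi(t',x)$ equals a fixed large constant. The bound already
proved, applied to $\underline u$, gives
$u(t,x)\ge\underline u(t',x)\ge c\delta(x)$. Otherwise $x$ lies in a bounded set,
and $u(t,x)\ge\underline u(1,x)\ge c\delta(x)$.
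\end{proof}

\section{Convergence near the front}\label{sec:convergence}

In this section we identify the amplitude left undetermined in \eqref{eq:outer}. It
is a function of $x$ rather than a constant, and we absorb it into a new gauge.
Recall $\phi_T$ from \eqref{eq:phiT}.

\begin{proposition}\label{prop:sharp}
For each $\theta>0$ and all large $T$, there is $L$ such that for all large $t$,
\[
\bigg|\frac{u(t,x)}{\xi\,t^{-3/2}e^{2t}G_{\phi_T}(x)}-1\bigg|\le\theta
\qquad\text{whenever }L\le\xi(t,x)\le t^{1/3}.
\]
\end{proposition}

Unless stated otherwise, $w$, $\eta$, and $X$ now refer to the gauge $G$. For any
interval $\mathcal I$ of length $|\mathcal I|\ge1$,
\begin{equation}\label{eq:occupation}
\E_x\int_0^\tau\one_{\{D(X_s)\in\mathcal I\}}\,ds\le C|\mathcal I|.
\end{equation}
Indeed, by the strong Markov property we may assume that
$D(x)\in\overline{\mathcal I}$. For $|\mathcal I|\le s<\tau$, the event
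$D(X_s)\in\mathcal I$ forces $|\sqrt2W_s+Y_s|\ge s$, which has probability at most
$Cs^{-2}$. Define
\begin{equation}\label{eq:alpha}
\alpha_T(x):=\frac{G_{\phi_T}(x)}{G(x)}
=\frac1{\sqrt\pi}\,\E_x\int_0^\tau(\eta_+w)(T,X_s)\,ds.
\end{equation}
Summing \eqref{eq:occupation} over slabs of width $\sqrt T$ and using
\eqref{eq:outer}, we see that $\alpha_T\le C$ for large $T$. Moreover, the region
$\eta>M\sqrt T$ contributes at most $CM^{-2}$ to \eqref{eq:alpha}. If $D(x)\ge3T$,
then $X$ must cross the slab $\sqrt T\le\eta(T,\cdot)\le2\sqrt T$. By
Proposition~\ref{prop:coupling}, it spends an expected time at least $c\sqrt T$
there, and $\eta w\ge cT^{-1/2}$ on the slab. Thus
\begin{equation}\label{eq:alphalow}
\alpha_T\ge c\qquad\text{on }\{D\ge3T\}.
\end{equation}

\subsection{Regularity in time}
We first show that $w$ does not oscillate on time scales shorter than $\sqrt t$. The
proof adapts Mineka's coupling of random walks \cite{Mi}.

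\begin{lemma}\label{lem:time}
For small $\theta>0$ and all large $t$, we have $|w(t+s,x)-w(t,x)|\le C\theta/t$ for
all $x\in\Omega$ and $0\le s\le\theta^3\sqrt t$.
\end{lemma}

\begin{proof}
Let $F$ be bounded and $v(s,x):=\E_x[F(X_s);\tau>s]$. We claim that for $r\ge2$ and
$s\ge0$,
\begin{equation}\label{eq:Mineka}
|v(r+s,x)-v(r,x)|\le C(1+s)r^{-1/2}\|F\|_\infty.
\end{equation}
It suffices to treat $s\in[0,1]$. By the parabolic Harnack inequality, $\mu_1$ and
$\mu_{1+s}$ both dominate $c\mu_{1/2}\one_{\{\delta>c\}}$. By \eqref{eq:mu} and
$\kappa\le\Lambda$, the mass of this function is bounded below when $c$ is small. So
there is a kernel $\underline\mu\le\min\{\mu_1,\mu_{1+s}\}$ whose mass is a constant
$c_0>0$.

Run $X$ for $n=\lfloor r/2\rfloor$ steps, each of duration $1$ or $1+s$ with equal
probability. If $\sigma\le r$ is the total duration, then
$v(r',x)=\E[v(r'-\sigma,X_\sigma);\sigma<\tau]$ for all $r'\ge r$. We may realize
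each step so that, with probability $c_0$, the new position is drawn from
$\underline\mu/c_0$ and the duration is decided by an independent fair coin. The
number $N$ of such steps is $\mathrm{Bin}(n,c_0)$. Given everything except these
coins, $X_\sigma$ is fixed and $\sigma$ is a constant plus
$s\,\mathrm{Bin}(N,\frac12)$. Shifting $\sigma$ by $s$ changes its conditional law
by at most $C(N+1)^{-1/2}$ in total variation. This proves \eqref{eq:Mineka}.

If $\eta(t,x)\le\theta\sqrt t$, both terms in the lemma are at most $C\theta/t$ by
\eqref{eq:outer}. Otherwise, take $r=\theta^3t$ and $F=w(t-r,\cdot)\le C/t$. For the
duration $r+s$ and $\eta_0=\eta(t+s,x)\ge\frac12\theta\sqrt t$, \eqref{eq:sandwich}
gives $\P_x(\cS^+)\ge1-C\theta$. Thus \eqref{eq:FK} and \eqref{eq:steplow} yield
$|w(t+s,x)-v(r+s,x)|\le C\theta/t$. The same holds with $s=0$, and we conclude by
\eqref{eq:Mineka}.
\end{proof}

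\subsection{The leading edge}

\begin{lemma}\label{lem:profile}
For each $\theta>0$ there is $N\ge4$ such that, for all large $T$, we have
$|w-\alpha_T\Phi_0|\le\theta\Phi_1$ at time $NT$.
\end{lemma}

\begin{proof}
By \eqref{eq:outer} and $\alpha_T\le C$, the bound holds for large $T$ where
$\eta/\sqrt{NT}\notin[M^{-1},M]$, with $M=M(\theta)$ independent of $N$. In the
remaining range, $T\Phi_1\ge c_M/N$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\limsup\big|Tw(NT,x)-\alpha_T(x)\Phi_0(N,y_*)\big|\le CN^{-2}
\end{equation}
along any sequence $(T,x)$ with $T\to\infty$ and $\eta(NT,x)/\sqrt T\to y_*>0$. We
pass to subsequences freely.

Let $r_1:=(N-1)T-T^{2/3}$. For $s\in[0,N-1]$, define
\[
Z_s:=T^{-1/2}\big[D(X_{sT\wedge r_1})-D(x)+2(sT\wedge r_1)\big].
\]
Define a measure $\Pi_T$ on $\R\times C([0,N-1])$ by
\[
\Pi_T(F):=\sqrt T\;\E_x\int_0^\tau w(T,X_r)\,
F\big(\eta(T,X_r)/\sqrt T,\,Z\big)\,dr.
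\]
By \eqref{eq:outer} and \eqref{eq:occupation}, its first marginal gives mass at most
$C(1+|j|)^{-4}$ to $[j,j+1]$. Along a subsequence, this marginal converges to a
measure $\varpi(dy)\le C\Phi_0(1,y)\,dy$, and
$\alpha_T(x)\to\pi^{-1/2}\int y\,d\varpi$. By Proposition~\ref{prop:coupling}, the
times with $|r-(N-1)T|>T^{2/3}$ contribute $o(1)$ to the mass of $\Pi_T$.

\emph{Step 1: independence.} We claim that $\Pi_T$ converges weakly to the product
of $\varpi$ and the law of $\sqrt2W$. Let $0\le\chi\in C_c^\infty(\R)$, and let
$\mathcal F$ be a bounded continuous functional. Set
\[
\psi:=\sqrt T\,w(T,\cdot)\,\chi\big(\eta(T,\cdot)/\sqrt T\big),\qquad
\alpha:=G_{G\psi}/G=\E_{\,\cdot}\int_0^\tau\psi(X_r)\,dr.
\]
Both $\psi$ and $\alpha$ are bounded uniformly in $T$, by \eqref{eq:occupation}.
Hence $h:=(1+\alpha)G$ is a gauge with a constant $\Lambda$ independent of $T$. Its
killing rate is supported in $\{D\le2T+C\sqrt T\}$. Let $\E^h$ refer to its
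diffusion. On $\{\tau>r_1\}$, the law of this diffusion up to time $r_1$ has density
$(1+\alpha(X_{r_1}))/(1+\alpha(x))$ with respect to the law for $G$. By the Markov
property at time $r_1$,
\begin{align*}
\Pi_T(\chi\otimes\mathcal F)
&=\E_x[\alpha(X_{r_1})\mathcal F(Z);\tau>r_1]+o(1)\\
&=(1+\alpha(x))\,\E^h_x[\mathcal F(Z);\tau>r_1]-\E_x[\mathcal F(Z);\tau>r_1]+o(1).
\end{align*}
Proposition~\ref{prop:coupling} applies to both gauges, and $D_h=D+O(1)$. So both
expectations in the last line tend to $\E\mathcal F(\sqrt2W)$. Since
$\alpha(x)\to\int\chi\,d\varpi$, the claim follows.

\emph{Step 2: the profile.} Define $t(y')$ by $\eta(t(y'),x)=y'\sqrt T$, and let
$\Theta\in C_c((0,\infty))$ be nonnegative. Then
\[
\int\Theta(y')\,Tw(t(y'),x)\,dy'
=2\sqrt T\int\Theta\big(\eta(T+r,x)/\sqrt T\big)\,w(T+r,x)\,dr.
\]
By \eqref{eq:steplow} and \eqref{eq:stepup}, $w(T+r,x)$ lies between the two
quantities $\E_x[w(T,X_r);\cS^\pm]$, up to an error $o(1/T)$. Write
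$y=\eta(T,X_r)/\sqrt T$. Outside an event of superpolynomially small probability,
and for $|r-(N-1)T|\le T^{2/3}$, we have
\[
\eta(T+r-s,X_s)/\sqrt T=y-Z_{N-1}+Z_{(s/T)\wedge(N-1)}+o(1)
\qquad\text{uniformly in }s\le r.
\]
Under the limit in Step 1, the minimum of the right side has no atom at $0$. Hence
the integral converges to
\[
2\int\E\Big[\Theta\big(y-\sqrt2W_{N-1}\big);\
\min_{s\le N-1}\big(y-\sqrt2(W_{N-1}-W_s)\big)>0\Big]\,\varpi(dy).
\]
By time reversal, this equals $2\iint\Theta(y')k_{N-1}(y,y')\,dy'\,\varpi(dy)$,
where $k$ is the Dirichlet heat kernel of the half-line. Lemma~\ref{lem:time} shows
that the functions $y'\mapsto Tw(t(y'),x)$ are asymptotically equicontinuous. Thus
\[
Tw(NT,x)\to2\int k_{N-1}(y,y_*)\,\varpi(dy).
\]
Finally, $k$ is odd in $y$, so Taylor's formula gives
\[
k_{N-1}(y,y_*)=(4\pi)^{-1/2}\,y\,\Phi_0(N,y_*)+O\big((y+y^3)N^{-2}\big).
\]
Integrating against $\varpi$, we obtain \eqref{eq:goal}.
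\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $\theta$ be small, and take $N$ from Lemma~\ref{lem:profile}. Multiply $\phi_T$
by a smooth cutoff in $\eta(T,\cdot)/\sqrt T$ that equals $1$ below $M$ and $0$ above
$M+1$, and then add $\theta\phi_0$. Call the result $\phi$, and write
$h:=G_\phi=\tilde\alpha G$. For $M=M(\theta)$ large, we have
$|\tilde\alpha-\alpha_T|\le2\theta$ and $\theta\le\tilde\alpha\le C$. Also
$\phi\le CG$. So $h$ is a gauge comparable to $G$, with a constant $\Lambda(\theta)$
independent of $T$. For large $T$, we have $D_h\le NT$ on the support of $\phi$.

The quantities attached to $h$ are $w_h=w/\tilde\alpha$ and
$\eta_h=\eta-\log\tilde\alpha$. We claim that at time $NT$,
\[
|w_h-\Phi_0(NT,\eta_h)|\le C\theta\,\Phi_1(NT,\eta_h)
\]
for large $T$, with $C$ independent of $\theta$. On $\{D\ge3T\}$ this follows from
Lemma~\ref{lem:profile} and \eqref{eq:alphalow}. Elsewhere $\eta_h\le-T$, and it
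follows from \eqref{eq:crude}.

We apply Lemma~\ref{lem:outer} to $h$ from time $NT$, with $A=1$ and $B=C\theta$.
This is permitted for large $T$, because $\Lambda$ does not depend on $T$. Then
Proposition~\ref{prop:inner} applies with $A^\pm=1\pm C\theta$. Since $D_h-D$ is
bounded and $\frac12-\frac\eps3>\frac13$, we obtain the desired estimate with $h$ in
place of $G_{\phi_T}$ and $C\theta$ in place of $\theta$. Finally,
$|h/G_{\phi_T}-1|\le C\theta$ on $\{D\ge3T\}$ by \eqref{eq:alphalow}.
\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
Let $h_T:=\int K(\cdot,y)\phi_T(y)\,dy$ and $h_*:=\int K(\cdot,y)\phi_0(y)\,dy$.
Harnack's inequality gives $\Gamma(x,y)\le CG(x)$ for $y$ in a bounded set and $x$
far from it. Combining bounded convergence with the uniform tail bound for
\eqref{eq:alpha}, we find
\[
t_n^{-3/2}e^{2t_n}G_{\phi_T}(x_n+x)\to h_T(x),\qquad
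\xi(t_n+t,x_n+x)\to\xi_{h_*}(t,x).
\]
The function $h_*$ solves $\Delta h_*=h_*$ and inherits \eqref{eq:H} from $G$, so it
is a gauge on $\Omega_\infty$. The $h_T$ solve the same equation, and
$ch_*\le h_T\le Ch_*$ for large $T$.

Let $U$ be a subsequential limit of $u(t_n+\cdot,x_n+\cdot)$. It solves
\eqref{eq:KPP} on $\R\times\Omega_\infty$, and $U\le C\delta$. By
Proposition~\ref{prop:sharp}, for each $\theta>0$ and all large $T$,
\[
\big|U/(\xi_{h_*}e^{2t}h_T)-1\big|\le\theta\qquad
\text{where }\xi_{h_*}>L(\theta,T).
\]
Letting $t\to-\infty$, we see that $h_T/h_{T'}\to1$ uniformly as $T,T'\to\infty$.
Hence $h=\lim h_T$ exists and is a gauge on $\Omega_\infty$ with $\kappa=0$, and $U$
satisfies \eqref{eq:tail}.

It remains to prove uniqueness, which also gives convergence along the whole
sequence. Let $U_1,U_2$ be two solutions satisfying \eqref{eq:tail}, and set
$V:=|U_1-U_2|/(e^{2t}h)$. Since $U_i\le C\delta$, we have $V\le Ce^{\xi_h}$. By
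\eqref{eq:tail}, for each small $\theta>0$ there is $L$ such that
$V\le\theta((\xi_h)_++L)$ on $\R\times\Omega_\infty$. Because $f'\le1$, the function
$(U_1-U_2)/(e^{2t}h)$ has the representation \eqref{eq:FK} with a nonnegative $g$.
Integrability follows from the linear bound on $V$. So $V$ is a submartingale along
the diffusion of $h$. We may therefore iterate \eqref{eq:improve}, at all times,
until $L\le\log^2\theta$. This gives $V\le C\theta((\xi_h)_++\log^2\theta)$. Letting
$\theta\to0$, we conclude that $V=0$.
\end{proof}

\section{Geometry and examples}\label{sec:geometry}

\subsection{A sharp Harnack inequality}
The following lemma reduces \eqref{eq:H} to the existence of wide paths that are
nearly geodesic. It does not assume \eqref{eq:H}.

\begin{lemma}\label{lem:tube}
Let $\ell\ge1$. If $x$ and $y$ are joined by a curve of length $L$ that stays at
distance at least $2\ell$ from $\partial\Omega$, then
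$|D(x)-D(y)|\le L+C(\ell+L/\ell^2)$.
\end{lemma}

\begin{proof}
Let $\chi_\ell$ be the mollifier at scale $\ell$ built from the square of a smooth
bump, so that $\int|\nabla\chi_\ell|^2/\chi_\ell\le C\ell^{-2}$. Put $z=-\log G$ and
$z_\ell=z*\chi_\ell$. On the curve, $|z_\ell-D|\le C\ell$ by \eqref{eq:Harnack}. Let
$\mathcal V:=|\nabla z|^2*\chi_\ell-|\nabla z_\ell|^2$ be the variance of $\nabla z$
under the mollifier. Since $\int\nabla\chi_\ell=0$, Cauchy--Schwarz gives
$|\Delta z_\ell|\le C\ell^{-1}\mathcal V^{1/2}$. By \eqref{eq:z} and $\kappa\ge0$,
\[
|\nabla z_\ell|^2\le1+\Delta z_\ell-\mathcal V\le1+C\ell^{-2}.
\]
Now integrate along the curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
(i) Let $\rho=\rho(x,y)\ge1$ and $\ell=\rho^{1/3}$. Take a curve from $x$ to $y$ of
length at most $\rho+1$, and translate it upward by $C\ell$. It then lies at
distance at least $2\ell$ from the boundary. By \eqref{eq:Harnack}, moving the
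endpoints changes $D$ by $O(\ell)$. So Lemma~\ref{lem:tube} gives \eqref{eq:H} with
$\gamma=\frac13$. The lower bound on $D$ is \eqref{eq:Dlower}.

(ii) Let $\Omega$ be the epigraph of a smooth concave function that is affine on
$(-\infty,0]$ and equals $x_1^{(1+3\nu)/2}$ for $x_1\ge1$. The complement is convex,
so we have global coordinates $(s,n)$. Here $n$ is the distance to the boundary, and
$s$ is the arclength of the nearest boundary point, measured from $x_1=1$. The metric
is $dn^2+(1+\varkappa n)^2ds^2$. For $s\ge0$, the curvature satisfies
$\varkappa\le1$ and $\varkappa^{2/3}\asymp(1+s)^{\nu-1}$. Given $S>0$, apply
\eqref{eq:Agmon} with
\[
\psi=\int_0^{s_+\wedge S}\big(1+\tfrac1{10}\varkappa^{2/3}\big).
\]
Consider a normal ray with $0<s<S$. Where $n\ge\varkappa^{-1/3}$, we have
$|\nabla\psi|\le1$. Where $n\le\varkappa^{-1/3}$, we have
$|\nabla\psi|^2-1\le\frac14\varkappa^{2/3}$, and the Jacobian $1+\varkappa n$ lies in
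$[1,2]$. Since $\chi=0$ at $n=0$, Poincar\'e's inequality on $[0,\varkappa^{-1/3}]$
shows that the ray makes a nonnegative contribution to \eqref{eq:Agmon}. Hence
$\int_{\{s>S\}}\chi^2\le C$. At the point $x$ with coordinates $(S+2,1)$, Harnack's
inequality gives $D(x)\ge S+cS^\nu-C$, while $\rho(x,o)\le S+C$.

(iii) Let $x_1\le y_1$, and let $\rho=|x-y|$ be large. If $x_1\ge\rho$, move both
points toward the axis by at most $\rho^\alpha$, so that they lie at distance at
least $c\rho^\alpha$ from the boundary. By convexity, the same holds along the
segment joining them. Lemma~\ref{lem:tube} then gives an error
$C(\rho^\alpha+\rho^{1-2\alpha})\le C\rho^\gamma$. If $x_1<\rho$, move both points to
the axis at a cost $C\rho^\alpha$. We then apply Lemma~\ref{lem:tube} on the dyadic
pieces $[2^k,2^{k+1}]$ of the axis with $\ell=c2^{k\alpha}$. The errors again sum to
at most $C\rho^\gamma$. This proves \eqref{eq:H}.

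Now let $\alpha<\frac14$, and let $v:=e^{t(1+\Delta)}u_0\ge u$. Fix a large time $T$
and a small $\theta>0$. Set $\lambda=1-\theta$, $q=2/\theta$, and $F=v/G^\lambda$. By
\eqref{eq:z},
\[
\partial_tF=\Delta F+2\lambda b\cdot\nabla F
+(1+\lambda^2-\lambda\theta\Delta z-\lambda^2\kappa)F.
\]
We multiply by $F^{q-1}$ and integrate. There are no boundary terms, since
$F^q=O(\delta^2)$. The drift contributes $\lambda\theta\int F^q\Delta z$, which
cancels the term in $\Delta z$. Since $4(q-1)/q^2\ge\theta$, we get
\[
\frac1q\frac d{dt}\int F^q\le(1+\lambda^2)\int F^q-\theta\int|\nabla F^{q/2}|^2.
\]
For $1\le t\le T$, the Gaussian bound on $v$ and \eqref{eq:Harnack} give
$\int_{\{x_1>MT\}}F^q\le1$ for a large constant $M$. They also give
$\|F(1)\|_{L^q}\le C$. On the cross-sections with $x_1\le MT$, Poincar\'e's
inequality holds with constant $cT^{-2\alpha}$. Therefore
\[
\|F(T)\|_{L^q}\le C\exp\big[(1+\lambda^2-c\theta T^{-2\alpha})T\big].
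\]
Let $x$ be the point of the axis with $\xi(T-1,x)=0$, so that
$G(x)\le CT^{3/2}e^{-2T}$. The parabolic Harnack inequality yields
\[
u(T-1,x)\le CG(x)^\lambda\|F(T)\|_{L^q}
\le CT^{3/2}\exp\big[(\theta^2-c\theta T^{-2\alpha})T\big].
\]
We choose $\theta=\frac c2T^{-2\alpha}$ and note that $1-4\alpha=2\gamma-1$.
\end{proof}

\subsection{Cylinders}

\begin{proof}[Proof of Corollary~\ref{cor:cylinder}]
The domain $\Omega$ is a Lipschitz epigraph, so Theorem~\ref{thm:convergence}
applies. We use the following results of Gyrya and Saloff-Coste \cite{GSC}. The
domain $\omega$ carries a positive harmonic function $\mathfrak h$ that vanishes on
$\partial\omega$; we normalize $\mathfrak h(y_0)=1$. The measure $\mathfrak h^2dy$ is
doubling. The kernel $p_t^\omega(y,y')/(\mathfrak h(y)\mathfrak h(y'))$ satisfies
two-sided Gaussian bounds and the scale-invariant parabolic Harnack inequality up to
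the boundary. In particular, $p_t^\omega(y_0,y_0)$ is bounded below by a negative
power of $t$ for large $t$. The H\"older continuity implied by the Harnack
inequality gives
\[
\frac{p_s^\omega(y,y')}{p_t^\omega(y_0,y_0)}\to\mathfrak h(y)\mathfrak h(y')
\qquad\text{as }t\to\infty\text{ and }s/t\to1.
\]
Now
\[
\Gamma\big((x_1,y),(0,y')\big)
=\int_0^\infty\frac{e^{-s-x_1^2/(4s)}}{\sqrt{4\pi s}}\,p_s^\omega(y,y')\,ds.
\]
The weight multiplying $p^\omega_s$ has total mass $\frac12e^{-|x_1|}$. As
$x_1\to\infty$, all but an exponentially small fraction of this mass lies where
$2s/x_1$ is close to $1$. It follows that
\[
t^{-3/2}e^{2t}\,\Gamma\big((m(t)+x_1,y),(x_1',y')\big)\to
\tfrac12e^{x_1'-x_1}\mathfrak h(y)\mathfrak h(y')\qquad\text{as }t\to\infty.
\]
So for any $t_n\to\infty$, the points $x_n=(m(t_n),y_0)$ form a front sequence, and
its kernel does not depend on $(t_n)$. Undoing the translation by $y_0$, we have
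$h=e^{x_\infty-x_1}\mathfrak h(y)$ for some $x_\infty\in\R$. For each $s$, the
function $U_h(t+s,x_1+2s,y)$ also satisfies \eqref{eq:tail}. By uniqueness,
$U_h=\Psi(x_1-x_\infty-2t,y)$ for a profile $\Psi$ that does not depend on
$x_\infty$.
\end{proof}

\end{document}
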